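\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Proposition}{Proposition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\pom}{\partial\Omega}
\newcommand{\bom}{\overline\Omega}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\title{Boundary regularity for the affine Plateau problem in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Trudinger and Wang recently proved that solutions of the affine Plateau problem
are smooth in the interior. We prove that, in every dimension, they are smooth up
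to the boundary and have the prescribed tangent planes there. We also show that
the first boundary value problem for the affine mean curvature equation has a
unique globally smooth solution, for any smooth bounded domain and any smooth,
uniformly convex boundary data.
\end{abstract}

\maketitle

\section{Introduction}

The affine Plateau problem of Chern \cite{Ch} and Calabi \cite{Ca} asks for a
locally convex hypersurface of greatest affine area with a given boundary and
given tangent planes along that boundary. For the graph of a convex function $u$
over a domain $\Om\subset\R^n$, $n\ge2$, the affine area is
$$A(u)=\int_\Om[\det D^2u]^\theta,\qquad \theta=\frac1{n+2}.$$
The Euler equation of the functional $J(u)=A(u)-\theta\int_\Om fu$ is the affine
mean curvature equation
\begin{equation}\label{eq}
U^{ij}w_{ij}=f,\qquad w=[\det D^2u]^{\theta-1},
\end{equation}
where $(U^{ij})$ is the cofactor matrix of $D^2u$. The Plateau problem corresponds
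to the first boundary value problem
\begin{equation}\label{bc}
u=\phi,\qquad Du=D\phi\qquad\text{on }\pom .
\end{equation}

The interior theory of \eqref{eq} is now well developed. Trudinger and Wang
proved the affine Bernstein theorem for surfaces in \cite{TW1}. It was extended
to $3\le n\le9$ in \cite{O1}, and it fails for $n\ge10$ \cite{TW4,O2}. In
\cite{TW2} they obtained weak solutions of the Plateau problem as maximizers of
the affine area, with the condition on the tangent planes relaxed to an inclusion
of Gauss images. They proved interior smoothness for $n=2$ in \cite{TW2} and for
all $n$ in \cite{TW4}. See \cite{Z} for the analogous problem for Abreu's equation.

These results leave open whether the maximizer solves the boundary value problem,
and whether it is smooth at the boundary. The first question was raised in
\cite{TW2,W}. By analogy with the mean convexity condition for minimal graphs, it
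was suggested there that some further hypothesis might be needed, and smooth
solvability was conjectured for data $\phi$ of positive affine mean curvature; see
\cite{Le17}. In this paper we answer both questions affirmatively in all
dimensions, with no hypothesis on the affine mean curvature of $\phi$ or on the
curvature of $\pom$.

Global regularity is known for the second boundary value problem, in which $u$ and
$w$ are prescribed \cite{TW3,CW,Le16}. Under \eqref{bc} the linear equation for
$w$ has no boundary condition, and bounding $w$ on $\pom$ is the main difficulty.
We do this by a blow-up argument in three stages.

First we show that $u$ separates from its boundary tangent planes at a rate
controlled by two powers, both superlinear. The blow-ups at the boundary therefore
form a compact family of solutions in the half-space $\{x_n>0\}$, with
$u=\frac12|x'|^2$ and $u_n=0$ on $\{x_n=0\}$. Next we prove for this family the
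sharp inequality
$$x_n^2\det D^2u\le 2\min\big\{u-\tfrac12|x'|^2,\ u^*-\tfrac12|D_{x'}u|^2\big\},
\qquad u^*=x\cdot Du-u .$$
Finally we bound $\det D^2u$ from below by a barrier depending on $x_n$, $u_n$ and
$u-\frac12|x'|^2$. This barrier is not scale invariant. It is close to sharp at
the boundary and weakens away from it, which is what allows the argument to work
in every dimension. The upper and lower bounds together force every blow-up to be
quadratic.

The scheme of localization, blow-up and classification follows Savin's work on the
Monge-Amp\`ere equation \cite{S1,S2}. We also use the determinant estimates of
\cite{TW1,TW2}, and an idea from \cite[Lemma 5.2]{TW4} in Lemma \ref{L3.1}.

The paper is organized as follows. Section 2 contains the main results and the
interior estimates. The growth estimates at the boundary are proved in Section 3,
and the half-space solutions are studied in Section 4. We treat the first boundary
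value problem in Section 5 and the general Plateau problem in Section 6.

\section{Main results and preliminaries}

\subsection{Main results}
We call a function \emph{uniformly convex} on a set if its Hessian is positive
definite there. For $\phi$ convex in a ball containing $\bom$, let
$\overline S[\phi,\Om]$ be the set of convex functions in the ball which agree
with $\phi$ outside $\Om$. The functional $A$ is extended to this set through the
pointwise second derivatives. It is upper semicontinuous, and for bounded $f$ the
functional $J$ has a unique maximizer \cite[Lemma 2.2, Theorem 2.1]{TW2}.

\begin{Theorem}\label{T1}
Let $\Om$ be a smooth bounded domain in $\R^n$, $n\ge2$, let $\phi$ be smooth and
uniformly convex in a ball containing $\bom$, and let $f\in L^\infty(\Om)$. Then
\eqref{eq}, \eqref{bc} has a unique solution $u$ which is uniformly convex in
$\bom$ and lies in $W^{4,p}(\Om)$ for all $p<\infty$. It is the maximizer of $J$
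in $\overline S[\phi,\Om]$. Moreover,
\begin{itemize}
\item[(i)] if $f\in C^\alpha(\bom)$, $0<\alpha<1$, then $u\in C^{4,\alpha}(\bom)$;
\item[(ii)] if $f\in C^\infty(\bom)$, then $u\in C^\infty(\bom)$.
\end{itemize}
\end{Theorem}

For the general problem, let $\M_0\subset\R^{n+1}$ be a compact, connected, smooth,
locally uniformly convex hypersurface with smooth boundary $\Gamma$. Continue it
across $\Gamma$ by a smooth, locally uniformly convex collar $\M_0^c$. The class
$\overline S[\M_0]$ of \cite{TW2,TW4} consists of the hypersurfaces $\M$ with
boundary $\Gamma$ obtained by deforming $\M_0$ while $\M\cup\M_0^c$ remains locally
convex. The affine area attains its maximum on this class when the Gauss image of
$\M_0$ contains no hemisphere \cite[Theorem 3.1]{TW2}.

\begin{Theorem}\label{T2}
Let $n\ge2$ and suppose the Gauss image of $\M_0$ contains no hemisphere. Then
every maximizer of the affine area in $\overline S[\M_0]$ is $C^\infty$ smooth and
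locally uniformly convex up to $\Gamma$, and is tangent to $\M_0$ along $\Gamma$.
\end{Theorem}

The proof of Theorem \ref{T1} does not rely on \cite{TW4}. For Theorem \ref{T2} we
use the interior regularity theorem \cite[Theorem 2.4]{TW4}.

\subsection{The linearized operator}
For a smooth, uniformly convex solution of \eqref{eq} we write
$$d=\det D^2u,\quad y=Du,\quad u^*=x\cdot y-u,\quad
\lan\nabla a,\nabla b\ran=u^{ij}a_ib_j,$$
where $(u^{ij})=(D^2u)^{-1}$. Norms $|\nabla a|$ refer to this inner product, and
$\lan\nabla x_i,\nabla y_j\ran=\delta_{ij}$. Set
$$\LL v=u^{ij}v_{ij}-(1-\theta)\lan\nabla\log d,\nabla v\ran .$$
Then \eqref{eq} reads $\LL\log d=-fd^{-\theta}/(1-\theta)$. Let
$L_0=u^{ij}\partial_{x_i}\partial_{x_j}$ and
$L_*=u_{ij}\partial_{y_i}\partial_{y_j}$, so that $L_0u=L_*u^*=n$. Since
$u^{ij}u_{ijk}=(\log d)_k$, we have
\begin{equation}\label{Lv}
\LL v=L_0v-(1-\theta)\lan\nabla\log d,\nabla v\ran
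     =L_*v+\theta\lan\nabla\log d,\nabla v\ran .
\end{equation}
Hence if $F=F_1+F_2$, then at a critical point of $\log d-F$,
\begin{equation}\label{LF}
\LL F=L_0F_1+L_*F_2-(1-\theta)|\nabla F_1|^2+\theta|\nabla F_2|^2
-(1-2\theta)\lan\nabla F_1,\nabla F_2\ran .
\end{equation}

\subsection{A priori estimates}
Parts (i) and (ii) of the next lemma are versions of \cite[Lemmas 4.1, 4.2]{TW2}.
Part (iii) is a weighted form of (ii).

\begin{Lemma}\label{L2.1}
Let $u$ be a smooth, uniformly convex solution of \eqref{eq} near the closure of a
bounded open set $U$, with $|f|\le R$. Let $0<\eta\le R$ in $U$ and $\eta=0$ on
$\partial U$. The following hold in $U$, with $C,c>0$ depending only on $n$ and $R$.
\begin{itemize}
\item[(i)] If $\eta+u$ is affine and $|Du|,|D\eta|\le R$, then $d\le C\eta^{-n}$.
\item[(ii)] If $\eta=a\cdot y-Ku^*-b$ with constants $a,b$ and $K>0$, and
$|a|,K,|x|\le R$, then $d\ge c\,\eta^{n+2}$.
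\item[(iii)] If in (ii) $a=e_n$, $b\ge0$, and $\ell=x_n+Ku>0$ on $\overline U$,
then $d\ge c\,\eta^{n+2}\ell^{-1-\theta}$.
\end{itemize}
\end{Lemma}

\begin{proof}
For (i) take $F_1=-n\log\eta$ and $F_2=-\eps|y|^2$ with $\eps=(4R^2)^{-1}$. As
$n(1-\theta)\ge1$, at a maximum point of $\log d-F$ formula \eqref{LF} gives
$-Cd^{-\theta}\le\LL F\le C/\eta-\eps\Delta u$. Thus $d\eta^n\le C$ at that point,
and so throughout $U$.

For (iii) take $F_1=\eps|x|^2-(1+\theta)\log\ell$ and $F_2=(n+2)\log\eta$. Then
$L_*F_2+\theta|\nabla F_2|^2=-n(n+2)K/\eta$. Using
$|a+b|^2\le(1-\theta^2)^{-1}|a|^2+\theta^{-2}|b|^2$, we get for small $\eps$
$$L_0F_1-(1-\theta)|\nabla F_1|^2\ge\eps\tr(u^{ij})-(1+\theta)nK/\ell .$$
Since $(1-2\theta)(n+2)=n$, the last term in \eqref{LF} equals
$n(1+\theta)\lan\nabla\ell,\nabla\eta\ran/(\ell\eta)+O(1/\eta)$, and
$$\lan\nabla\ell,\nabla\eta\ran=(e_n+Ky)\cdot(e_n-Kx)=1+K(\eta+b)-K\ell .$$
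The terms in $K/\ell$ cancel. At a minimum point of $\log d-F$ we obtain
$$\eps\tr(u^{ij})+\frac n{\ell\eta}\le\frac C\eta+Cd^{-\theta}.$$
Because $\theta<1/n$, the last term can be absorbed. So $d\ge c\eta^n$ and
$\ell\ge c$ at that point, and (iii) follows. For (ii), omit $\log\ell$ from $F_1$.
\end{proof}

\begin{Lemma}\label{L2.2}
Let $u_j\to u$ locally uniformly, where $u_j$ are convex functions on a convex open
set containing an open set $\mathcal O$. Suppose that on each compact subset of
$\mathcal O$, for large $j$, $u_j$ is a smooth, uniformly convex solution of
\eqref{eq} with $|f_j|\le R$. For $\bar x\in\mathcal O$ let $\Sigma(\bar x)$ be the
union of the contact sets of the supporting planes of $u$ at $\bar x$. If each
$\Sigma(\bar x)$ is a compact subset of $\mathcal O$, then $u_j$ is bounded in
$W^{4,p}_{loc}(\mathcal O)$ for all $p$, and $u$ is uniformly convex in
$\mathcal O$. In particular $u_j\to u$ in $C^3_{loc}(\mathcal O)$.
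\end{Lemma}

\begin{proof}
Take a neighbourhood $U'\Subset\mathcal O$ of $\Sigma(\bar x)$ and a supporting
function $\ell$ of $u$ at $\bar x$. For small $\delta$ and large $j$, both
$$\ell+\delta-u_j\qquad\text{and}\qquad \bar x\cdot Du_j-u_j^*-u_j(\bar x)+\delta$$
are negative on $\partial U'$ and exceed $\delta/2$ near $\bar x$. By Lemma
\ref{L2.1} (i), (ii), $\det D^2u_j$ is locally bounded above and below. By
Caffarelli's theorem \cite{C}, a contact set of $u$ with more than one point has no
extreme point in $\mathcal O$. Hence $u$ is strictly convex in $\mathcal O$. Now
apply \cite[Theorem 4.1]{TW2}, which bounds the interior $W^{4,p}$ norm in terms of
$\sup|f|$ and the modulus of convexity.
\end{proof}

\section{Growth estimates at the boundary}

\subsection{Normalization}
Our estimates are local. Let $\Om$ be a smooth bounded domain and $z_0\in\pom$, and
write $B_r=B_r(z_0)$. Let $\phi$ be smooth and uniformly convex on
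$\overline B_{2r_0}$. We denote by $\ell_x$ any supporting function of $u$ at $x$,
and assume the following.
\begin{itemize}
\item[(H1)] $u$ is convex in $\R^n$ and $u\le K_0(1+|x|^2)$. Its restriction to
$\bom$ is a smooth, uniformly convex solution of \eqref{eq} with $|f|\le K_0$.
\item[(H2)] $u=\phi$ in $B_{2r_0}\setminus\Om$, and \eqref{bc} holds on
$\pom\cap B_{2r_0}$.
\item[(H3)] For $z\in\pom\cap B_{r_0}$ and $x\notin\Om$, both $u(x)-\ell_z(x)$ and
$u(z)-\ell_x(z)$ are at least $|x-z|^2/K_0$.
\end{itemize}
Constants $C,c$ depend only on $n,\Om,r_0,K_0$, the $C^5$ norm of $\phi$ and a lower
bound for $D^2\phi$. In arguments by contradiction these quantities are kept under
control along the sequence.

Fix $z\in\pom\cap B_{r_0}$. After subtracting $\ell_z$ and making a bounded affine
change of $x$, we may assume that $z=0$, $\phi=\frac12|x|^2+O(|x|^3)$, and $e_n$ is
the inner normal at $0$. We call the $x_n$-axis the \emph{axis at $z$}. Its direction
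$e(z)$ in the original coordinates is that of $(D^2\phi)^{-1}$ applied to the inner
normal, so $e(z)$ is smooth and transversal to $\pom$. With $x=(x',x_n)$, we have
\begin{align}
&u(x)\ge c|x'|^2,\quad u(x',0)\le C|x'|^2 &&\text{in }\R^n,\label{a}\\
&x_n\ge-Cu &&\text{in }\bom,\label{b}\\
&y_n\le Cu^* &&\text{outside }\Om\ \text{(for every subgradient $y$).}\label{c}
\end{align}
Indeed, for small $x$ the point $(x',-C|x'|^2)$ lies outside $\Om$, and the tangent
plane there gives $u(x)\ge\frac14|x'|^2$. This bound extends to $\Om$ by convexity
along rays, and holds outside $\Om$ by (H3). The upper bound in \eqref{a} follows
from the same comparison point and the local Lipschitz bound for $u$. If $x\in\bom$
and $x_n<-C|x'|^2$, then an initial part of $[0,x]$ of fixed length lies outside
$\Om$, so $u(x)\ge c$. This gives \eqref{b}. Outside $\Om$ we have $y_n\le C|x|^2$,
and $u^*\ge c|x|^2$ by (H3), which gives \eqref{c}.

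Define
$$g(\tau)=u(\tau e_n),\qquad \mu(\tau)=g(\tau)/\tau\qquad(\tau>0).$$
Then $\mu$ is positive and nondecreasing, it is bounded for bounded $\tau$, and it is
comparable to $\tau$ for large $\tau$. By \eqref{a} and convexity,
\begin{equation}\label{two}
c\big(|x'|^2+g(x_n/2)\big)\le u(x)\le C|x'|^2+g(2x_n)\qquad\text{for }x_n\ge0 .
\end{equation}
We use the rescalings
$$u_{z,\tau}(x)=h^{-1}u(\sqrt h\,x',\tau x_n),\qquad h=g(\tau).$$
They preserve \eqref{a} and \eqref{two}. They multiply the constants in \eqref{b} and
\eqref{c} by $\mu(\tau)$ and $\tau$ respectively, and $f$ by
$h^{1-\theta}\tau^{2\theta}$. All three factors are bounded for bounded $\tau$.

\subsection{The growth rate along the axis}

\begin{Lemma}\label{L3.1}
We have $g(2\tau)\le Cg(\tau)$ for all $\tau>0$.
\end{Lemma}

\begin{proof}
Otherwise $g_j(2t_j)/g_j(t_j)\to\infty$ for some solutions and some bounded $t_j$.
Divide $[t_j,2t_j]$ into a slowly increasing number of equal parts. On one of them
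the ratio of the end values of $g_j$ still tends to infinity. Let $\tau_j$ be the
point where $g_j$ equals their geometric mean, and let $u_j$ be the rescaling at
$\tau_j$. Then
$$u_j(\tau e_n)\to0\ \ (0\le\tau<1),\qquad u_j(\tau e_n)\to\infty\ \ (\tau>1),
\qquad \mu_j(\tau_j)\to0 .$$
By \eqref{a} and convexity, $u_j$ is locally bounded in $\{0<x_n<1\}$ and tends to
infinity locally uniformly in $\{x_n>1\}$. So a subsequence of the epigraphs $E_j$
converges to a closed convex set $E$ with interior points, and
$$P=(e_n,0)\in E\subset\{x_n\le1,\ x_{n+1}\ge c|x'|^2\}.$$
By (H3), a point outside the rescaled domain with $u_j\le1$ has
$x_n\le C\mu_j(\tau_j)$. Hence near $P$ the hypersurfaces $\partial E_j$ are smooth
solutions.

The function $\zeta=x_{n+1}+1-x_n$ is positive on $E\setminus\{P\}$, and the cap
$E\cap\{\zeta\le\delta\}$ lies in a box with $n-1$ sides $C\sqrt\delta$ and two sides
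$\delta$. Choose a direction pointing from $P$ into the interior of $E$. Near $P$,
the $\partial E_j$ are uniformly Lipschitz graphs in this direction, and $\zeta$
increases along it. Since \eqref{eq} is affine invariant, Lemma \ref{L2.1}(i) applies
with $\eta$ a multiple of $\delta_0-\zeta$, for a small fixed $\delta_0$. It bounds the
Gauss curvature of $\partial E_j$ near $P$. So for small $\delta$ and large $j$, the
Gauss image of $\partial E_j\cap\{\zeta\le\delta\}$ has measure at most
$C\delta^{(n+1)/2}$.

On the other hand, let $1\le\beta\le2$ and $|v|\le c\sqrt\delta$. The affine function
$x_{n+1}+\beta(1-x_n)-v\cdot x'$ vanishes at $P$ and is at least $\delta/2$ on
$E\cap\{\zeta=\delta\}$. For large $j$ it therefore attains its minimum over $E_j$ in
$\{\zeta\le\delta\}$. So the Gauss image has measure at least $c\delta^{(n-1)/2}$, a
contradiction for small $\delta$.
\end{proof}

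\begin{Lemma}\label{L3.2}
Let $\eps=\theta^2$. There are constants $C_0$ and $N\ge2$ such that
\begin{equation}\label{growth}
C_0^{-1}(r/\tau)^{1+\eps}g(\tau)\le g(r)\le C_0(r/\tau)^Ng(\tau)
\end{equation}
for $0<\tau\le1$ and $r\ge\tau$. In particular
$c\tau^N\le g(\tau)\le C\tau^{1+\eps}$ for $\tau\le1$.
\end{Lemma}

\begin{proof}
The second inequality follows from Lemma \ref{L3.1}. For the first, let $T$ minimize
$\mu(r)/r^\eps$ on $[\tau,\infty)$. Then $T\le C$, and it suffices to show $T\le C\tau$,
since then $\mu(r)\ge\mu(T)(r/T)^\eps\ge c\mu(\tau)(r/\tau)^\eps$ for $r\ge\tau$.
Replace $u$ by $u_{z,T}$, so that
\begin{equation}\label{mu}
\mu(1)=1,\qquad \mu(r)\ge r^\eps\quad\text{for }r\ge\tau/T .
\end{equation}

Fix $K\ge2$ larger than the constants in \eqref{b} and \eqref{c}. For $b>0$ let
$\eta=y_n-Ku^*-b$ and $U=\Om\cap\{\eta>0\}$. Then $U\Subset\Om$, and $\ell=x_n+Ku>0$ on
$\overline U$. Since $u^*\ge y_n-u(e_n)=y_n-1$, we have $0<y_n\le2$ and $u^*\le1$ in
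$U$. Also $|y'|^2\le Cu^*$ by \eqref{a}. Hence $u=x\cdot y-u^*\le C|x'|+2x_n^+$ in $U$.
With \eqref{two}, \eqref{mu} and \eqref{b}, this gives $|x|\le C$ in $U$. We apply Lemma
\ref{L2.1}(iii) and let $b\to0$ to get
\begin{equation}\label{dlow}
d\ge c\,(y_n-Ku^*)^{n+2}\ell^{-1-\theta}\qquad\text{wherever }y_n>Ku^* .
\end{equation}

For $r\le1$ consider the box $Q=\{|x'|\le\delta\sqrt{g(r)},\ r\le x_n\le2r\}$. By
\eqref{two}, Lemma \ref{L3.1} and convexity, we have on $Q$
$$|y'|\le C\sqrt{g(r)},\quad |y_n|\le C\mu(r),\quad u^*\le Cr\mu(r),\quad \ell\le Cr .$$
If $\delta$ is a small constant, then also $y_n\ge(u(x)-u(x',0))/x_n\ge c\mu(r)$. So for
$r\le c$ we have $y_n-Ku^*\ge c\mu(r)$ on $Q$, and in particular $Q\subset\Om$.
Integrating \eqref{dlow} over $Q$ gives
$$c\,\mu(r)^{n+2}r^{-\theta}g(r)^{(n-1)/2}\le|Du(Q)|\le C\mu(r)g(r)^{(n-1)/2},$$
that is, $\mu(r)^{n+1}\le Cr^\theta$. As $(n+1)\eps<\theta$, comparison with \eqref{mu}
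yields $\tau/T\ge c$.
\end{proof}

\subsection{Blow-up limits}
Let $H=\{x_n>0\}$. We denote by $\K$ the set of smooth, uniformly convex solutions of
\eqref{eq} in $H$, with $f=0$, such that
$$\psi:=u-\tfrac12|x'|^2>0$$
and, for every $x'$, the function $g=\psi(x',\cdot)$ satisfies \eqref{growth} for all
$0<\tau\le r$. The set $\K$ is invariant under the maps
\begin{equation}\label{group}
\psi(x',x_n)\mapsto\alpha^{-2}\psi(\alpha x'+a,\beta x_n),\qquad
\alpha,\beta>0,\ a\in\R^{n-1}.
\end{equation}

\begin{Lemma}\label{L3.3}
The set $\K_1=\{u\in\K: u(e_n)=1\}$ is compact in $C^3_{loc}(H)$. If $u_j$ satisfy
{\rm(H1)--(H3)}, $z_j\in\pom\cap B_{r_0/2}$ and $\tau_j\to0$, then a subsequence of
$(u_j)_{z_j,\tau_j}$ converges in $C^3_{loc}(H)$ to an element of $\K_1$.
\end{Lemma}

\begin{proof}
Consider the second statement, and write $h_j=g_j(\tau_j)$. Since $h_j/\tau_j\to0$, the
rescaled domains exhaust $H$, and the rescaled $f_j$ tend to zero. By \eqref{two} and
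\eqref{growth}, a subsequence converges locally uniformly in $H$ to a convex function $u$
with $u(e_n)=1$ and $u\ge c(|x'|^2+x_n^{1+\eps})-C$.

Fix $a\in\R^{n-1}$ and let $z_j'$ be the boundary point near $z_j$ lying over
$\sqrt{h_j}\,a$. After rescaling, the tangent plane at $z_j'$ converges to
$a\cdot x'-\frac12|a|^2$. As $e(z_j')=e_n+O(\sqrt{h_j})$, the axis at $z_j'$ converges to
the line $\{x'=a\}$. So $\psi\ge0$, and $\psi(a,\cdot)$ satisfies \eqref{growth}. If it
vanished somewhere it would vanish identically, contrary to the lower bound for $u$. Thus
$\psi>0$.

We check the hypothesis of Lemma \ref{L2.2}. The set $\Sigma(\bar x)$ is bounded because
$u$ is superlinear. If it accumulated at $(a,0)$, some supporting function at $\bar x$ would
have the form $a\cdot x'-\frac12|a|^2+\beta x_n$. Here $\beta\le0$, because
$\psi(a,\tau)=o(\tau)$. Then $\psi(\bar x)\le0$, a contradiction. So the convergence is in
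$C^3_{loc}$ and the limit is smooth by elliptic regularity. The same argument applies to a
sequence in $\K_1$.
\end{proof}

\noindent{\bf Remark 3.1.} The function $\frac12|x'|^2+g(x_n)$ with $g(0)=g'(0)=0$ and
$g''=(1+x_n)^{-(n+2)/(n+1)}$ solves \eqref{eq} in $H$ with $f=0$, and is not quadratic. It
grows linearly in $x_n$, and Lemma \ref{L3.2} excludes it as a blow-up limit.

\section{Solutions in the half-space}

\subsection{Invariant quantities}
For $u\in\K$ put $\xi=y'-x'$ and $\psi^*=u^*-\frac12|y'|^2$. The number $\psi^*$ is the
height of the boundary point $(y',0,\frac12|y'|^2)$ above the tangent plane at $x$, so
$\psi^*>0$. We have $x_ny_n=\psi+\psi^*+\frac12|\xi|^2$. Define
$$s=\frac{x_ny_n}\psi,\qquad t=s-1>0,\qquad G=\frac{y_n}{x_nd}.$$
For a quadratic solution, $t=G=1$. The quantities $s$, $G$ and $\psi^*/\psi$ are invariant
under \eqref{group}, and any point can be moved to $e_n$ with $u(e_n)=1$. By Lemma
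\ref{L3.3}, the values of $(s,G,\psi^*/\psi)$, over all $u\in\K$ and all points, form a
compact set. So every continuous function of these quantities attains its extreme values at
an interior point of some $u\in\K$.

Let $M=(u^{ab})_{a,b<n}$ and $\lambda=u_{nn}$. Then
\begin{equation}\label{M}
L_0\psi=n-\tr M,\qquad \det M=\lambda/d .
\end{equation}
Dually, $L_*\psi^*=n-\tr(u_{ab})_{a,b<n}$ and $\det(u_{ab})_{a,b<n}=u^{nn}d$.

We record a formula for $\LL F$ when
$$F=-\log x_n+\Lambda(\sigma,y_n),\qquad \sigma=\log(\psi/x_n).$$
Note that $s=y_ne^{-\sigma}$. At a critical point of $\log d-F$, use \eqref{group} to arrange
$x_n=y_n=1$. Then $\psi=1/s$, $d=1/G$, and
$$V:=\nabla\sigma=t\nabla x_n+sZ,\qquad Z=\sum_{a<n}\xi_a\nabla x_a .$$
Here $Z\perp\nabla y_n$, $\lan V,\nabla y_n\ran=t$ and $|\nabla y_n|^2=\lambda$. Write
$\nabla F=Y+\Lambda_y\nabla y_n$, where $Y=\Lambda_\sigma V-\nabla x_n$. By \eqref{Lv}, the
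drift terms in $\LL F$ add up to
$-|Y|^2-\Lambda_y\lan Y,\nabla y_n\ran+\theta|\nabla F|^2$. Also
$L_0\sigma=s(n-\tr M)-|V|^2-2\lan V,\nabla x_n\ran$. The chain rule now gives
\begin{equation}\label{master}
\begin{split}
\LL F={}&s\Lambda_\sigma(n-\tr M)
 +(\Lambda_{\sigma\sigma}-\Lambda_\sigma-\Lambda_\sigma^2)|V|^2+\lambda\Lambda_{yy}\\
 &+2t\Lambda_{\sigma y}+(1-t\Lambda_\sigma)\Lambda_y+\theta|\nabla F|^2 .
\end{split}
\end{equation}

\subsection{Upper bounds for the determinant}

\begin{Lemma}\label{L4.1}
Every $u\in\K$ satisfies
\begin{align}
x_n^2d&\le2\psi^*,\label{U1}\\
x_n^2d&\le2\psi,\label{U2}\\
x_n^2d&\le2\psi\,e^{-(t-2)/2}\qquad\text{where }t\ge2 .\label{U3}
\end{align}
\end{Lemma}

\begin{proof}
1. Let $e^X$ be the maximum of $x_n^2d/(2\psi^*)$ over $\K$. At a maximum point apply
\eqref{LF} with $F_1=-2\log x_n$ and $F_2=\log\psi^*$, and put $v=\psi^*u^{nn}/x_n^2$. Since
$\lan\nabla x_n,\nabla\psi^*\ran=x_n$, we have $|\nabla\psi^*|^2\ge\psi^*/v$. Moreover
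$$L_*\psi^*\le1-\log(u^{nn}d)=1-\log(2v)-X .$$
Hence $\psi^*\LL F\ge0$ gives
$$X\le3-4\theta-\Big[(2-4\theta)v+\frac{1-\theta}v+\log(2v)\Big].$$
The bracket has its minimum $3-4\theta$ at $v=\frac12$. This proves \eqref{U1}. When
$x_n=y_n=1$ it reads
\begin{equation}\label{U1b}
d\le2t/s-|\xi|^2 .
\end{equation}

2. Let $h$ be an affine, nonincreasing function of $s$. Suppose that
$(x_n^2d/2\psi)^\theta\le h(s)$ near a point with $t>1$, with equality at that point. Then
$\log d-F$ has a local maximum there, where $\Lambda=\log2+\sigma+\theta^{-1}\log h(s)$.
Normalize $x_n=y_n=1$ and put $b=-sh'/(\theta h)\ge0$. Then
$$\Lambda_\sigma=1+b,\quad\Lambda_y=-b,\quad
\Lambda_{\sigma y}=-\Lambda_{\sigma\sigma}=b+\theta b^2,\quad\Lambda_{yy}=-\theta b^2,$$
and \eqref{master} becomes
$$\LL F=a(n-\tr M)-\gamma|V|^2+\theta|Y|^2+ar,$$
where
$$a=s(1+b),\quad\gamma=(1+\theta)b^2+4b+2,\quad ar=tb^2+2tb+(1-2\theta)(t-1)b .$$
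We have $Y=\beta V+(s/t)Z$ with $\beta=1+b-1/t$, and $\gamma\ge(1+\theta)\beta^2$. The
components along $\nabla y_n$ contribute $-P/\lambda$ to $-\gamma|V|^2+\theta|Y|^2$, where
$$P=t^2(\gamma-\theta\beta^2)=ta(1+r)+t(t-1)-\theta(t-1)^2\ge ta(1+r).$$
By the Cauchy inequality, the orthogonal components contribute at most
$\theta(1+\theta)(s/t)^2|Z|^2\le ak\|M\|$. Here $\|M\|$ is the largest eigenvalue of $M$, and
by \eqref{U1b} and $\theta\le\frac14$,
$$k:=\frac{\theta(1+\theta)s|\xi|^2}{t^2(1+b)}\le\frac5{8t(1+b)} .$$
So $\LL F\ge0$ implies $\tr M-k\|M\|+P/(a\lambda)\le n+r$. By \eqref{M} and the inequality of
arithmetic and geometric means,
\begin{equation}\label{AG}
(1-k)\,GP/a\le(1+r/n)^n .
\end{equation}

3. Suppose the maximum of $x_n^2d/2\psi$ over $\K$ is attained at a point with $t>1$. Apply
Step 2 with $h$ constant. Then $b=r=0$ and $2t<P\le2t^2$, so \eqref{AG} gives
$$d\ge(1-k)P/s>2t/s-|\xi|^2,$$
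contradicting \eqref{U1b}. Thus $t\le1$ at every maximum point, and there
$x_n^2d/2\psi\le t\le1$ by \eqref{U1b}. This proves \eqref{U2}. It also shows that \eqref{U2}
is strict where $t>1$.

4. For \eqref{U3} it suffices to show that $(x_n^2d/2\psi)^\theta\le1-\theta(t-2)/2$ where
$t\ge2$. Suppose this fails. By Step 3 and compactness there is a largest
$\alpha\in(0,\frac12)$ such that
$$(x_n^2d/2\psi)^\theta\le h:=1-\theta\alpha(t-2)\qquad\text{where }t\ge2,$$
for all $u\in\K$, and equality holds at some point with $t>2$. At that point
$G=\frac s2h^{-n-2}$ and $b=\alpha s/h\ge3\alpha$. Also
$$r\le\bar r:=\alpha t/h+\delta,\qquad\delta=2-3/s\ge1 .$$
The function $(1+r/n)^n/(1+r)$ increases for $r\ge0$, so \eqref{AG} gives
$(1-k)Gt(1+\bar r)\le(1+\bar r/n)^n$. Since $\alpha t=2\alpha+(n+2)(1-h)$, we have
$$h(1+\bar r/n)\le1+\frac{2\alpha+\delta+2(1-h)}n,\qquad\text{so}\qquad
(1+\bar r/n)^n\le h^{-n-2}e^{2\alpha+\delta}.$$
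Using $1+\bar r\ge2+2\alpha$, we arrive at
$$(1+\alpha)\Big(t-\frac5{8+24\alpha}\Big)se^{-\delta}\le e^{2\alpha}.$$
The left side increases with $t$ for $t\ge2$. Therefore
$$3(1+\alpha)\Big(2-\frac5{8+24\alpha}\Big)\le e^{1+2\alpha}.$$
The left side is log-concave in $\alpha$. It equals $33/8>e$ at $\alpha=0$ and $63/8>e^2$ at
$\alpha=\frac12$. This is a contradiction.
\end{proof}

\subsection{A lower barrier}
For $c\ge0$ and $m\ge0$ define
\begin{equation}\label{barrier}
\G_c(s,m)=\frac s2\,e^{1+I-\kappa t},\qquad
\kappa=\frac1{1+m^{2/3}},\qquad I=c-\frac32\log\kappa .
\end{equation}
This function increases with $m$, and tends to infinity as $m\to\infty$, uniformly for bounded
$s$. Note that $\G_c(2,0)=e^c$.

\begin{Lemma}\label{L4.2}
Let $u\in\K$, $0<c\le\frac1{10}$ and $m_0\ge0$. If $G\le\G_c(s,m_0\psi/x_n)$ in $H$, then the
inequality is strict at every point.
\end{Lemma}

\begin{proof}
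Suppose equality holds at some point, and normalize $x_n=y_n=1$ there. This only changes $m_0$.
Then $\log d-F$ has a minimum at the point, where
$$\Lambda=\log2-1+\sigma-I+\kappa t ,$$
and $\kappa$, $I$ are evaluated at $m=m_0e^\sigma$. So $\LL F\le0$. Put $q=1-\kappa$. Then
$\kappa_\sigma=-\frac23\kappa q$ and $I_\sigma=q$. Define
$$\chi=\kappa-\kappa_\sigma=\frac{\kappa(5-2\kappa)}3\le1,\qquad
\rho=\frac\kappa\chi=\frac1{1+2q/3},\qquad
\nu=-\frac{\chi_\sigma}\chi=\frac{2q(5-4\kappa)}{3(5-2\kappa)} .$$
We compute
$$\Lambda_\sigma=-\chi t,\quad\Lambda_{\sigma\sigma}=\chi(s+\nu t),\quad
\Lambda_y=\kappa s,\quad\Lambda_{\sigma y}=-\chi s,\quad\Lambda_{yy}=0 .$$
With $X=\chi t$, $a=sX$ and $Q=1+(2+\nu-X)t$, formula \eqref{master} gives
$$\LL F\ge a(\tr M-n)+\chi Q|V|^2-2a+(1+\chi t^2)\kappa s .$$
Now $\tr M-n\ge\log(\lambda G)-1$ by \eqref{M}, and $|V|^2\ge t^2/\lambda$. If $Q>0$, we minimize
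over $\lambda$ and insert $G=\G_c$ to obtain $\LL F\ge aW$, where
$$W=I+\log\frac{tQ}2+\frac\rho t-1=I-\log\chi+\log\frac{XQ}2+\frac\kappa X-1 .$$
We reach a contradiction by showing that $Q>0$ and $W>0$.

We have $I>\frac32q$. By \eqref{U2}, $G\ge s/2$, that is, $\kappa t\le1+I$. Hence
\begin{equation}\label{reg}
X\le(1+I)(1+2q/3)\le(1+I)(1+4I/9).
\end{equation}
We also use the function
$$D(v)=1-\frac1v-\log\frac{v(1+2v-v^2)}2,\qquad
D'(v)=(v-1)\Big[\frac2{1+2v-v^2}-\frac1{v^2}\Big].$$
On $(0,1]$ we have $D\le D(1)=0$. On $[1,2]$ the bracket increases, so $D$ is a convex function
of $(v-1)^2$. As $D(2)=\frac12$, it follows that $D(v)\le\frac12(v-1)^2$ there.

\smallskip
\noindent{\it Case 1): $X\le1$.} Put $v=t/\rho$. If $v\le1$, then $Q\ge\rho(1+2v-v^2)$, so
$W\ge I+2\log\rho-D(v)$. If $v>1$, then $Q\ge1+t\ge2\rho$, so
$W\ge I+2\log\rho+\log v+1/v-1$. In both cases
$$W\ge I+2\log\rho>\tfrac32q-\tfrac43q\ge0 .$$

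\smallskip
\noindent{\it Case 2): $1<X\le2$.} Since $t\ge X$, we have $Q\ge1+2X-X^2>0$. Using
$-\log\chi\ge q/3$ and $q\le2I/3$, we get
$$W\ge I-\log\chi-\frac qX-D(X)\ge I\Big(\frac{11}9-\frac2{3X}\Big)-\frac{(X-1)^2}2 .$$
By \eqref{reg}, $I\ge\frac47(X-1)$. Therefore
$$\frac W{X-1}\ge\frac47\Big(\frac{11}9-\frac2{3X}\Big)-\frac{X-1}2 .$$
The right side is concave in $X$. It equals $\frac{20}{63}$ at $X=1$ and $\frac1{126}$ at $X=2$, so
it is positive.

\smallskip
\noindent{\it Case 3): $X>2$.} If $\kappa\ge0.7$, then $I<0.64$ and \eqref{reg} gives $X<2$. So
$\kappa<0.7$, which implies $\nu\ge0.4q$. As $t\ge X>2$, \eqref{U3} gives
$1+I-\kappa t\ge(t-2)/2$, that is, $t\le(2+I)/(\kappa+\frac12)$. From
$-\log\kappa\le0.4/\kappa-1-\log0.4$ we get $\kappa(2+I)\le0.6+2\kappa$. Hence
$$X\le\frac{(5-2\kappa)(0.6+2\kappa)}{3\kappa+1.5}\le2+0.4q\le2+\nu .$$
The middle inequality is equivalent to $2.8\kappa^2-2.2\kappa+0.6\ge0$, which always holds. Thus
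$Q\ge1$. Since $\log(X/2)+\kappa/X\ge\kappa/2$,
$$W\ge-\tfrac32\log\kappa-\log\chi+\tfrac12\kappa-1 .$$
The right side decreases with $\kappa$ and exceeds $0.05$ at $\kappa=0.7$.
\end{proof}

\begin{Corollary}\label{C4.1}
If $u\in\K_1$ satisfies $G\le\G_{1/10}(s,0)$ in $H$, then $u=\frac12|x'|^2+x_n^2$.
\end{Corollary}

\begin{proof}
The elements of $\K$ satisfying this inequality form a closed set, invariant under \eqref{group}. So
$G/\G_0(s,0)$ attains a maximum $e^c$ over this set, with $c\le\frac1{10}$. By Lemma \ref{L4.2} with
$m_0=0$ we must have $c\le0$. Thus $G\le\frac s2e^{1-t}$. By \eqref{U1b}, $G\ge s/(2t)$. Hence
$te^{1-t}\ge1$, which forces $t=1$ and $G=1$. Then \eqref{U1b} gives $\xi=0$. So $\psi$ depends on
$x_n$ alone and $x_n\psi_n=2\psi$.
\end{proof}

\section{Regularity for the first boundary value problem}

\subsection{The blow-up limits are quadratic}
We return to a function $u$ satisfying (H1)--(H3).

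\begin{Lemma}\label{L5.1}
As $\tau\to0$, $u_{z,\tau}\to\frac12|x'|^2+x_n^2$ in $C^3_{loc}(H)$, uniformly for
$z\in\pom\cap B_{r_0/4}$ and for $u$ satisfying {\rm(H1)--(H3)}.
\end{Lemma}

\begin{proof}
For $z\in\pom\cap B_{r_0/2}$ and small $\tau$, we define, in the coordinates normalized at $z$,
$$s(z,\tau)=\frac{\tau g'(\tau)}{g(\tau)},\qquad
G(z,\tau)=\frac{g'(\tau)}{\tau\,d(\tau e_n)},\qquad \mu(z,\tau)=\frac{g(\tau)}\tau .$$
By Lemma \ref{L3.3} there is a uniform $\tau_0\le1$ such that $s,G\le C$ for $\tau\le\tau_0$. Let
$\zeta(z)=r_0/2-|z-z_0|$, and let $K(u)\ge0$ be the least constant $K$ such that
\begin{equation}\label{slide}
G\le\G_{1/10}\big(s,K\mu/\zeta^2\big)\qquad
\text{for }z\in\pom\cap B_{r_0/2},\ 0<\tau\le\tau_0 .
\end{equation}
To see that $K(u)$ exists, note that $D^2u(z)=\operatorname{diag}(1,\dots,1,u_{nn})$ by \eqref{bc}. So
for our fixed smooth $u$ we have $(s,G)\to(2,1)$ as $\tau\to0$, uniformly in $z$. As
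$\G_{1/10}(2,0)>1$, \eqref{slide} is strict for small $\tau$, whatever $K$ is. For the remaining $\tau$
it holds when $K$ is large, and if $K>0$ it is strict when $\zeta$ is small. So $K(u)$ is finite, and if
$K(u)>0$ then equality holds in \eqref{slide} at some $(z,\tau)$.

\smallskip
\noindent\underline{Claim}: $K(u)\le C$.

Otherwise there are $u_j$ with $K_j=K(u_j)\to\infty$ and equality at $(z_j,\tau_j)$. Write
$\mu_j=\mu(z_j,\tau_j)$ and $\zeta_j=\zeta(z_j)$. Since $s$ and $G$ are bounded, so is
$m_j=K_j\mu_j/\zeta_j^2$, and we may assume $m_j\to m_0\ge0$. Then $\mu_j=o(\zeta_j^2)$. Hence
$\tau_j\to0$ by Lemma \ref{L3.2}, and $\sqrt{h_j}=o(\zeta_j)$, where $h_j=\tau_j\mu_j$.

By Lemma \ref{L3.3}, a subsequence of $(u_j)_{z_j,\tau_j}$ converges to some $v\in\K_1$. Given $x\in H$,
let $z_j'$ be the boundary point over $\sqrt{h_j}\,x'$. The values of $s$, $G$ and $\mu/\mu_j$ at
$(z_j',\tau_jx_n)$ converge to the values of $s$, $G$ and $\psi/x_n$ for $v$ at $x$. Also
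$\zeta(z_j')/\zeta_j\to1$. So $v$ satisfies $G\le\G_{1/10}(s,m_0\psi/x_n)$ in $H$, with equality at
$e_n$. This contradicts Lemma \ref{L4.2} and proves the claim.

\smallskip
Now $\mu\le C\tau^\eps$ by Lemma \ref{L3.2}. By the claim, every blow-up limit with base points in
$B_{r_0/4}$ satisfies $G\le\G_{1/10}(s,0)$. Corollary \ref{C4.1} completes the proof.
\end{proof}

\subsection{The boundary estimate}
Let $\Theta=(u^{ia}u^{jb}u^{kc}u_{ijk}u_{abc})^{1/2}$. This quantity is unchanged by affine maps of $x$,
and is multiplied by $\sqrt h$ when $u$ is divided by $h$. We use the following observation, familiar
from the theory of self-concordant functions \cite{NN}. For vectors $e$ and $v$ we have
$|\partial_e\log u_{vv}|\le\Theta\sqrt{u_{ee}}$. So if $\Theta\le K$ on a segment $[x,x+e]$, then
$D^2u(x)$ and $D^2u(x+e)$ are comparable, within the factor
\begin{equation}\label{sc}
\exp\Big(K\sqrt{u_e(x+e)-u_e(x)}\Big).
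\end{equation}

\begin{Proposition}\label{P5.1}
Under {\rm(H1)--(H3)} there are uniform constants $r,C,C_p$ such that
$$C^{-1}|v|^2\le u_{vv}\le C|v|^2\ \text{ in }\bom\cap B_r,\qquad
\|u\|_{W^{4,p}(\Om\cap B_r)}\le C_p .$$
\end{Proposition}

\begin{proof}
By Lemma \ref{L5.1},
\begin{equation}\label{small}
g(\tau)\,\Theta^2(z+\tau e(z))\to0\qquad\text{uniformly as }\tau\to0 .
\end{equation}
Fix a small $r$ such that every point of $\bom\cap B_r$ has the form $z+\tau e(z)$ with
$z\in\pom\cap B_{r_0/4}$, and with the left side of \eqref{small} at most $1$. We claim that
$(r-|x-z_0|)^N\Theta(x)\le C$ in $\bom\cap B_r$.

If not, take solutions for which the maxima tend to infinity, attained at $x_j=z_j+\tau_je(z_j)$. Put
$h_j=\Theta(x_j)^{-2}\to0$ and define $r_j$ by $g_j(r_j)=h_j$. By \eqref{small} and \eqref{growth},
$r_j\to0$ and $\tau_j/r_j\to0$. Let $v_j=(u_j)_{z_j,r_j}$, defined on the rescaled domain $\Om_j$. In the
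original coordinates, a bounded set has diameter at most $Ch_j^{1/N}=o(r-|x_j-z_0|)$. So for large $j$,
$$\Theta[v_j]\le2^N\ \text{ in }\overline\Om_j\cap\{|x|<2\},\qquad
\Theta[v_j]=1\ \text{ at }(\tau_j/r_j)e_n .$$
As $h_j/r_j\to0$, the boundaries $\partial\Om_j$ converge locally in $C^4$ to $\{x_n=0\}$. On
$\partial\Om_j$ the functions $v_j$ and $Dv_j$ are locally bounded in $C^4$. Indeed, before rescaling we
have $\phi=\frac12|x'|^2+O(|x'|^3)$ and $\phi_n=O(|x'|^2)$ along $\pom$.

By Lemma \ref{L5.1}, $D^2v_j$ is bounded above and below on $\{x_n=1,\ |x'|\le1\}$. Applying \eqref{sc}
along vertical segments, we get the same bounds down to $\partial\Om_j$. Then $D^3v_j$ is bounded too.
Equation \eqref{eq} now takes the form
\begin{equation}\label{lin}
v_j^{ik}v_j^{lm}\,\partial_{iklm}v_j=O(1),
\end{equation}
with uniformly elliptic Lipschitz coefficients and Dirichlet boundary conditions. The $L^p$ estimates of
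\cite{ADN} bound $v_j$ in $W^{4,p}$, hence in $C^{3,\alpha}$, up to the boundary near $0$. Since the limit is
quadratic, $\Theta[v_j]\to0$ uniformly near $0$. This contradiction proves the claim.

By Lemmas \ref{L5.1} and \ref{L3.2}, $D^2u$ is bounded above and below at $z+\tau e(z)$ for a small fixed
$\tau$. By the claim and \eqref{sc}, it is bounded above and below near $z_0$, and so $D^3u$ is bounded there.
The $W^{4,p}$ estimate follows as for \eqref{lin}, after decreasing $r$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
We may modify $\phi$ away from $\bom$ so that it is smooth and uniformly convex in $\R^n$, and quadratic near
infinity. First let $f$ be smooth. For $0\le\beta\le1$ consider \eqref{eq}, \eqref{bc} with the data
$$\phi_\beta=(1-\beta)\tfrac12|x|^2+\beta\phi,\qquad f_\beta=\beta f .$$
For $\beta=0$ the function $\frac12|x|^2$ is a solution.

The equation can be written as $(d^\theta u^{ij})_{ij}=f_\beta$. The negative of its linearization has the
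quadratic form
$$\int_\Om d^\theta\big[u^{ia}u^{jb}v_{ij}v_{ab}-\theta(u^{ij}v_{ij})^2\big]
\ge(1-n\theta)\int_\Om d^\theta u^{ia}u^{jb}v_{ij}v_{ab},$$
which is coercive on $H^2_0(\Om)$. By the Schauder theory \cite{ADN} and the implicit function theorem, the set
of $\beta$ for which there is a uniformly convex solution in $C^{4,\alpha}(\bom)$ is open. These solutions lie in
$C^\infty(\bom)$.

Extend such a solution by $\phi_\beta$ outside $\Om$. The extension is $C^{1,1}$ with positive Hessian almost
everywhere, so it is convex. It satisfies (H1)--(H3) at every $z_0\in\pom$, uniformly in $\beta$. Thus Proposition
\ref{P5.1} gives estimates in a fixed neighbourhood of $\pom$ in $\bom$. Any limit of solutions is strictly convex
there, so Lemma \ref{L2.2} applies with $\mathcal O=\Om$. We obtain
\begin{equation}\label{global}
C^{-1}|v|^2\le u_{vv}\le C|v|^2\ \text{ in }\bom,\qquad\|u\|_{W^{4,p}(\Om)}\le C_p,
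\end{equation}
with constants depending on $f$ only through $\sup|f|$. The Schauder estimates then show that the set of admissible
$\beta$ is closed. So there is a solution for $\beta=1$. For $f\in L^\infty(\Om)$ we approximate $f$ by smooth
functions and use \eqref{global}. Assertions (i) and (ii) follow from \cite{ADN}.

Finally, let $v\in\overline S[\phi,\Om]$ and let $\gamma$ be the outer normal of $\pom$. The distributional Hessian of
$v$ dominates its pointwise Hessian. By concavity and integration by parts,
$$J(v)-J(u)\le\theta\int_{\pom}wU^{ij}\gamma_i\gamma_j\,\partial_\gamma(v-u)\le0,$$
where the derivative of $v$ is taken from inside $\Om$. So every solution is the maximizer, and the solution is unique.
\qed

\section{Regularity for the affine Plateau problem}

\noindent{\bf Proof of Theorem \ref{T2}.}
Let $\M$ be a maximizer and fix a point of $\Gamma$. By \cite[Lemma 3.2]{TW2}, near this point $\M\cup\M_0^c$ is the graph
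of a convex Lipschitz function $u$ over a small ball $B_{4r}=B_{4r}(0)$. There is a smooth domain $\Om$ with $0\in\pom$ such
that $\M$ lies over $\Om$, and $u=\phi$ outside $\Om$, where $\phi$ is smooth and uniformly convex. By
\cite[Theorem 2.4]{TW4}, a maximizer is strictly convex and smooth in the interior. It is then locally uniformly convex there
\cite[Theorem 6.2]{TW2}. In particular $u$ is strictly convex in $B_{4r}$.

Fix a smooth domain $\Om'\subset\Om\cap B_r$ which coincides with $\Om$ near $0$. Replacing $u$ by an element of
$\overline S[u,\Om']$ keeps $\M$ in $\overline S[\M_0]$. So $u$ is the maximizer of $A$ in $\overline S[u,\Om']$. We
approximate it by solutions given by Theorem \ref{T1}.

\smallskip
1. \emph{Smooth boundary data.} Near $\pom\cap\overline B_{3r}$ define
$$\phi_*(z+\tau e(z))=\ell_z(z+\tau e(z)),\qquad z\in\pom .$$
This is the envelope of the tangent planes of $\phi$ along $\pom$. It is smooth and convex, and the kernel of its Hessian is
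spanned by $e(z)$. It agrees with $\phi$ to first order on $\pom$, and $u>\phi_*$ off $\pom$.

Let $\delta$ be the signed distance to $\pom$. For large $j$ and small $\eps_j>0$, the function $\phi_*+\eps_j\delta^2$ is
uniformly convex in $\{|\delta|\le1/j\}$. It is larger than $u-\eps_j$ near $\{\delta=0\}$ and smaller near $\{|\delta|=1/j\}$.
Let $\phi_j$ be a regularized maximum of these two functions in the strip, with regularization parameter much smaller than
$\eps_j$, and let $\phi_j=u-\eps_j$ outside the strip. Then $\phi_j$ is smooth and uniformly convex in $B_{3r}$, it agrees with
$\phi$ to first order on $\pom$, and $\phi_j\to u$ uniformly.

\smallskip
2. \emph{Convergence.} Let $u_j$ be the solution in $\Om'$ with data $\phi_j$ and $f=0$. Extend it by $\phi_j$ in
$\Om\setminus\Om'$ and by $\phi$ outside $\Om$. This gives a convex function in $B_{3r}$. Any subsequential limit $\bar u$ lies
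in $\overline S[u,\Om']$. By upper semicontinuity and the maximality of $u_j$, the affine areas over $\Om'$ satisfy
$$A(\bar u)\ge\limsup A(u_j)\ge\limsup A(\phi_j)\ge A(u).$$
The maximizer is unique, so $u_j\to u$ uniformly.

\smallskip
3. \emph{Uniform estimates.} For a large fixed $K$, replace $u_j$ by $\max\{u_j,K(|x|^2-4r^2)\}$, continued by the second
function outside $B_{3r}$. This does not change $u_j$ in $B_r$. Conditions (H1) and (H2) then hold for $\Om'$, with $z_0=0$ and
a small $r_0$. Condition (H3) holds for $x\in B_{2r_0}$ because $u_j=\phi$ there outside $\Om'$, and for large $|x|$ by the
choice of extension. For the remaining $x$ it holds uniformly for large $j$, because $u$ is strictly convex.

Proposition \ref{P5.1} and the Schauder estimates now bound $(D^2u_j)^{-1}$ and all derivatives of $u_j$ in a fixed neighbourhood
of $0$ in $\bom$. Hence $u$ is smooth and uniformly convex up to $\pom$ near $0$, and $Du=D\phi$ there. \qed

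\begin{thebibliography}{TW4}

\bibitem[ADN]{ADN} S. Agmon, A. Douglis and L. Nirenberg, Estimates near the boundary for solutions of elliptic partial
differential equations satisfying general boundary conditions I, Comm. Pure Appl. Math. 12 (1959), 623--727.

\bibitem[C]{C} L. A. Caffarelli, A localization property of viscosity solutions to the Monge-Amp\`ere equation and their strict
convexity, Ann. of Math. 131 (1990), 129--134.

\bibitem[Ca]{Ca} E. Calabi, Hypersurfaces with maximal affinely invariant area, Amer. J. Math. 104 (1982), 91--126.

\bibitem[CW]{CW} A. Chau and B. Weinkove, Monge-Amp\`ere functionals and the second boundary value problem, Math. Res. Lett. 22
(2015), 1005--1022.

\bibitem[Ch]{Ch} S. S. Chern, Affine minimal hypersurfaces, in Minimal submanifolds and geodesics (Tokyo, 1977), North-Holland,
1979, 17--30.

\bibitem[Le16]{Le16} N. Q. Le, $W^{4,p}$ solution to the second boundary value problem of the prescribed affine mean curvature and
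Abreu's equations, J. Differential Equations 260 (2016), 4285--4300.

\bibitem[Le17]{Le17} N. Q. Le, The second boundary value problem of the prescribed affine mean curvature equation and related
linearized Monge-Amp\`ere equation, arXiv:1702.08366.

\bibitem[NN]{NN} Y. Nesterov and A. Nemirovskii, Interior-point polynomial algorithms in convex programming, SIAM, 1994.

\bibitem[O1]{O1} OpenAI, The affine Bernstein theorem in dimensions three through nine, preprint, 2026, github.com/openai/math.

\bibitem[O2]{O2} OpenAI, A smooth nonquadratic entire affine maximal graph in dimension ten, preprint, 2026,
github.com/openai/math.

\bibitem[S1]{S1} O. Savin, Pointwise $C^{2,\alpha}$ estimates at the boundary for the Monge-Amp\`ere equation, J. Amer. Math. Soc.
26 (2013), 63--99.

\bibitem[S2]{S2} O. Savin, A localization theorem and boundary regularity for a class of degenerate Monge-Amp\`ere equations,
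J. Differential Equations 256 (2014), 327--388.

\bibitem[TW1]{TW1} N. S. Trudinger and X.-J. Wang, The Bernstein problem for affine maximal hypersurfaces, Invent. Math. 140 (2000),
399--422.

\bibitem[TW2]{TW2} N. S. Trudinger and X.-J. Wang, The affine Plateau problem, J. Amer. Math. Soc. 18 (2005), 253--289.

\bibitem[TW3]{TW3} N. S. Trudinger and X.-J. Wang, Boundary regularity for the Monge-Amp\`ere and affine maximal surface equations,
Ann. of Math. 167 (2008), 993--1028.

\bibitem[TW4]{TW4} N. S. Trudinger and X.-J. Wang, The higher dimensional affine Bernstein and Plateau problems, arXiv preprint,
October 2026.

\bibitem[W]{W} X.-J. Wang, Affine maximal hypersurfaces, Proceedings of the ICM (Beijing, 2002), Vol. III, 221--231.

\bibitem[Z]{Z} B. Zhou, The first boundary value problem for Abreu's equation, Int. Math. Res. Not. (2012), 1439--1484.

\end{thebibliography}

\end{document}
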